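\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[margin=2.2cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem*{five}{Five Value Theorem}
\newtheorem*{main}{Main Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem*{dem}{Demailly's criterion}
\newtheorem*{dar}{Darondeau's theorem}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\GL}{GL}

\title{\bf Unicity of entire curves sharing\\ one generic hypersurface without multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
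\maketitle

\begin{abstract}
Let $D\subset\PP^n(\C)$ be a generic hypersurface of large degree $d$. We prove that a nonconstant entire curve $f\colon\C\to\PP^n(\C)$ is determined by the set $f^{-1}(D)$. More precisely, the common preimages of $D$ under two distinct nonconstant curves $f,g$ satisfy
\[
N^{[1]}_{f,g}(r,D)\le\frac{C_n}{\log d}\,\Big(N_f^{[1]}(r,D)+N_g^{[1]}(r,D)\Big)
\]
for all $r$ outside a set of finite measure. The curves may be degenerate, and they are not assumed to agree anywhere. This solves the unique range set problem, ignoring multiplicities, in every dimension.
\end{abstract}

\noindent\textbf{\textit{Keywords:}} Nevanlinna theory, unicity theorem, unique range set, jet differential, slanted vector field

\noindent\textbf{\textit{Mathematics Subject Classification 2020:}} 32H30, 30D35, 32Q45, 14J70

\section{Introduction and the main result}

We begin by fixing notation. Let $f\colon\C\to\PP^n$ be an entire curve with reduced representation $F=(F_0,\dots,F_n)$, and put $\|F\|=\max_i|F_i|$. Its \textsl{order function} is
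\[
T_f(r):=\frac1{2\pi}\int_0^{2\pi}\log\|F(re^{i\theta})\|\,d\theta .
\]
The \textsl{counting function} of a closed discrete set $Z\subset\C$ is
\[
N(r,Z):=\int_1^r\#\{z\in Z:|z|<t\}\,\frac{dt}{t}.
\]
If $g$ is a second curve and $D$ is a hypersurface containing neither $f(\C)$ nor $g(\C)$, we write
\[
N_f^{[1]}(r,D):=N\big(r,f^{-1}(D)\big),\qquad
N_{f,g}^{[1]}(r,D):=N\big(r,f^{-1}(D)\cap g^{-1}(D)\big).
\]
By the First Main Theorem, $N_f^{[1]}(r,D)\le(\deg D)\,T_f(r)+O(1)$. The symbol $\|$ after an inequality means that it holds for all $r>1$ outside a set of finite Lebesgue measure. \textsl{Generic} always refers to a nonempty Zariski open set of parameters.

How much of a curve is remembered by its preimages of a divisor? The first answer is due to Nevanlinna \cite{Nev}.

\begin{five}
Two nonconstant meromorphic functions on $\C$ which have the same preimage, as a set, of each of five distinct points of $\PP^1$ are equal.
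\end{five}

A problem going back to Gross \cite{Gross} asks for finite sets whose preimage as a whole determines the function. Frank and Reinders \cite{FR} found such a \textsl{unique range set} with $11$ elements when multiplicities are counted. Bartels \cite{Bar} found one with $17$ elements when they are ignored.

In higher dimension, Fujimoto \cite{Fuj} showed that a linearly nondegenerate curve is determined by the pullbacks, with multiplicities, of $3n+2$ hyperplanes in general position. Shirosaki \cite{Shi} constructed a single hypersurface whose pullback, again with multiplicities, determines algebraically nondegenerate curves. The theorems of Smiley \cite{Smi}, Chen--Yan \cite{CY} and Dulock--Ru \cite{DR} ignore multiplicities, but they suppose that $f=g$ on the shared preimages. That hypothesis bounds the shared counting function by $T_f+T_g+O(1)$ at once. Without it, one must control how often $(f,g)$ meets the subvariety $D\times D$, which has codimension two.

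Such control is available in the presence of a group law. Yamanoi \cite{Yam} used it to prove a unicity theorem for Zariski dense curves in abelian varieties, which Corvaja and Noguchi \cite{CN} extended to semiabelian varieties. For projective spaces, Griffiths' conjecture on the blow-up of $D\times D$ predicts
\begin{equation}\label{pred}
N_{f,g}^{[1]}(r,D)\le(n+1+\varepsilon)\big(T_f(r)+T_g(r)\big)\quad\|
\end{equation}
when $D$ is smooth and $(f,g)$ is Zariski dense. For $n=1$ this follows from the recent Second Main Theorem on surfaces of Guo, Hou and Xie \cite{GHX}. For $n\ge2$ the conjecture is open, and we know of no hypersurface that has been shown to be a unique range set ignoring multiplicities.

We prove that a generic hypersurface of high degree is such a set, for {\em all} nonconstant curves. In fact two distinct curves can share only a small proportion of their preimages.

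\begin{main}
For every $n\ge1$ there is a constant $C_n>1$ with the following property. Let $D\subset\PP^n$ be a generic hypersurface of degree $d\ge C_n$, and let $f,g\colon\C\to\PP^n$ be distinct nonconstant entire curves. Then
\[
N^{[1]}_{f,g}(r,D)\le\frac{C_n}{\log d}\,\Big(N_f^{[1]}(r,D)+N_g^{[1]}(r,D)\Big)\quad\|.
\]
If $\log d>2C_n$, two nonconstant entire curves with $f^{-1}(D)=g^{-1}(D)$ as sets are equal.
\end{main}

\begin{cor}
Let $X$ be a projective variety and let $A$ be a very ample line bundle on $X$. For all large $d$ and generic $D\in|dA|$, two nonconstant holomorphic maps $f,g\colon\C^p\to X$ with $f^{-1}(D)=g^{-1}(D)$ are equal.
\end{cor}

Smoothness of $D$ would not suffice, since one may compose $f$ with a projective automorphism of $D$. The degree required by our proof is very large, and we do not reach the proportion $O(1/d)$ suggested by \eqref{pred}.

The proof uses the jet differentials of Darondeau \cite{Dar} and Demailly \cite{Dem}, and a two-point version of Siu's slanted vector fields \cite{Siu}. The passage from these tools to truncated counting functions follows Huynh, Vu and Xie \cite{HVX}. To reach degenerate curves we work in a larger projective space, an idea of Riedl and Yang \cite{RY}. In place of their Grassmannian argument we use a multiplicity estimate, which applies to pairs of points. Standard facts of Nevanlinna theory can be found in \cite{NW}.

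\section{Admissible jet polynomials}

Fix integers $N,k,d\ge1$ and $s\in\{1,2\}$, the number of curves. We write formulas for $s=2$. When $s=1$, the letters $G$, $v$, $g$, $y$ are to be erased.

Let $S_e$ be the space of forms of degree $e$ in $X_0,\dots,X_N$, and put
\[
S:=S_d,\qquad R:=\C[t]/(t^{k+1}),\qquad J:=(R^{N+1})^s.
\]
We write $S^{(N)}$ and $J^{(N)}$ when the dimension matters. A point $\gamma=(F,G)\in J$ is a \textsl{jet}. Its coordinates $F_{i,j}$, $G_{i,j}$ are the coefficients of $t^j$ in $F_i$, $G_i$, and they are given \textsl{weight} $j$. A jet is \textsl{regular} if each of the pairs
\[
\big(F(0),F'(0)\big),\qquad\big(G(0),G'(0)\big),\qquad\big(F(0),G(0)\big)
\]
is linearly independent. For $s=1$ only the first condition is imposed.

A polynomial on $J$, or on $S\times J$, has \textsl{type} $(b,w)$ if it is homogeneous in $F$ and in $G$ separately, its total degree in $(F,G)$ is at most $b$, and all its monomials have weight at most the integer $w$.

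Let $u=\sum u_jt^j$, $v=\sum v_jt^j$ and $\tau=\sum\tau_jt^j$ be elements of $R$ with indeterminate coefficients. We use two \textsl{model ideals} in the polynomial ring of the $u_j,v_j$:
\begin{align*}
\fa_m&:=(u_0,\dots,u_k)^m&&(s=1),\\
\fb_a&:=\{p:\ u_0^a\text{ divides }p(u,u\tau)\text{ and }v_0^a\text{ divides }p(v\tau,v)\}&&(s=2).
\end{align*}
The second describes vanishing to order $a$ along the exceptional divisor of the blow-up of $\{u=v=0\}$, and it contains $(u_0,v_0)^a$. Both ideals are stable under multiplying $u$ and $v$ by arbitrary units of $R$.

Let $\fc$ be a model ideal. For $Q\in S$, let $\fc_Q\subset\C[J]$ be the ideal generated by the polynomials $p(Q(F),Q(G))$ with $p\in\fc$. When $Q$ is regarded as a variable, the same expressions generate an ideal $\fc_S\subset\C[S\times J]$. Let $\fm$ be the ideal generated by the products $F_{i,0}G_{i',0}$, or by the $F_{i,0}$ if $s=1$.

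We call $P\in\C[J]$ \textsl{$Q$-admissible} for $\fc$ if $\fm^\nu P\subset\fc_Q$ for some $\nu$. Equivalently, $P$ lies in $\fc_Q$ locally at every point outside the zero set of $\fm$. By faithful flatness, this may be tested in the analytic local rings. We call $P\in\C[S\times J]$ \textsl{universally admissible} if $\fm^\nu P\subset\fc_S$ for some $\nu$. In that case $P(Q,\cdot)$ is $Q$-admissible for every $Q$.

\section{Nevanlinna estimates for admissible polynomials}

For a meromorphic map $x$, let $j_kx(z)$ be the Taylor expansion of $x(z+t)$ modulo $t^{k+1}$. Part (i) below is a version in homogeneous coordinates of \cite[Theorem 3.1]{HVX}.

\begin{thm}\label{nev}
Let $D=\{Q=0\}$ with $0\ne Q\in S$. Let $f,g$ be nonconstant entire curves not contained in $D$, with reduced representations $F,G$. Let $\ell$ be a linear form with $\ell(F)\ell(G)\not\equiv0$, and put $x=F/\ell(F)$, $y=G/\ell(G)$. Suppose that $P$ has type $(b,w)$ and that $P(j_kx,j_ky)\not\equiv0$.
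\begin{itemize}
\item[\rm(i)] If $s=1$ and $P$ is $Q$-admissible for $\fa_m$, then
\[
(md-b-w)\,T_f(r)\le w\,N_f^{[1]}(r,D)+o(T_f(r))\quad\|.
\]
\item[\rm(ii)] If $s=2$ and $P$ is $Q$-admissible for $\fb_a$, then
\[
a\,N_{f,g}^{[1]}(r,D)\le\big(a+b+w+o(1)\big)\big(T_f(r)+T_g(r)\big)\quad\|.
\]
\end{itemize}
\end{thm}

\begin{proof}
Let $\Lambda$ be the maximum of $1$ and of the $|h^{(j)}/h|$, where $1\le j\le k$ and $h$ runs over the nonzero functions among $x_i$, $y_i$, $Q(x)$. By the lemma on the logarithmic derivative, the mean of $\log\Lambda$ on $|z|=r$ is $o(T_f+T_g)$ outside a set of finite measure. This includes rational curves, for which the mean is bounded.

Put $\widehat F=\ell(F)\,j_kx$ and $\widehat G=\ell(G)\,j_ky$. Then $\widehat F_{i,0}=F_i$ and $|\widehat F_{i,j}|\le\|F\|\Lambda$. By Leibniz' rule, $\widehat F_{i,j}$ has poles only at zeros of $\ell(F)$, of order at most $j$. The analogous statements hold for $\widehat G$.

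(i) We may assume that $P$ has degree exactly $b$. The coefficient $u_j$ of $Q(F)$, as a polynomial on $J$, has degree $d$ and weight $j$. Hence for each $i$ we can write
\[
F_{i,0}^\nu\,P=\sum_{|\alpha|=m}A_{i,\alpha}\,u_0^{\alpha_0}\cdots u_k^{\alpha_k},
\]
with $A_{i,\alpha}$ homogeneous of degree $\nu+b-md$ and every term of weight at most $w$. The nonzero meromorphic function $\psi=P(\widehat F)/Q(F)^m$ therefore satisfies
\[
\psi=\sum_{|\alpha|=m}\frac{A_{i,\alpha}(\widehat F)}{F_i^\nu}\prod_{j=1}^k\Big(\frac{Q(x)^{(j)}}{j!\,Q(x)}\Big)^{\alpha_j}.
\]
At each point use an index with $|F_i|=\|F\|$. We see that $\psi$ has poles only at zeros of $Q(F)\ell(F)$, of order at most $w$, and that $|\psi|\le C\|F\|^{b-md}\Lambda^w$. Jensen's formula gives
\[
-w\big(N_f^{[1]}(r,D)+T_f(r)\big)\le(b-md)\,T_f(r)+o(T_f(r))\quad\|.
\]

(ii) Let $(b_1,b_2)$ be the bidegree of $P$ and put $\psi=P(\widehat F,\widehat G)$. Its poles lie among the zeros of $\ell(F)\ell(G)$ and have order at most $w$. Moreover $|\psi|\le C\|F\|^{b_1}\|G\|^{b_2}\Lambda^w$.

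Let $z_0\in f^{-1}(D)\cap g^{-1}(D)$ be a point where $\ell(F)\ell(G)\neq0$. One of the germs $Q(x)$, $Q(y)$ at $z_0$ divides the other. So $p(j_kQ(x),j_kQ(y))$ vanishes to order at least $a$ at $z_0$ for every $p\in\fb_a$. Some $x_iy_{i'}$ is nonzero at $z_0$, so $\psi$ also vanishes to order at least $a$. Jensen's formula now yields
\[
a\big(N_{f,g}^{[1]}(r,D)-T_f-T_g\big)-w(T_f+T_g)\le b_1T_f+b_2T_g+o(T_f+T_g)\quad\|.\qedhere
\]
\end{proof}

\section{Existence of admissible polynomials}

We denote by $E^{GG}_{k,m}$ the Green--Griffiths bundles of jet differentials of order $k$ and weight $m$. Throughout this section $N\ge2$, and $h_k:=1+\frac12+\dots+\frac1k$.

\subsection{One curve}

We use \cite[Theorem 1.2]{Dar}, in the form stated in \cite[Proposition 2.1]{HVX}.

\begin{dar}
If $c\geq1$ is an integer and $D\subset\PP^N$ is smooth of degree $d\ge15(c+2)N^N$, then $E^{GG}_{N,m}T^*_{\PP^N}(\log D)\otimes\mathcal O(-cm)$ has a nonzero global section for large $m$.
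\end{dar}

\begin{pro}\label{one}
Let $s=1$, $k=N$, and let $D=\{Q=0\}$ be as in this theorem. For some $m\ge1$ there is a nonzero polynomial of type $((d-c)m,m)$ which is $Q$-admissible for $\fa_m$.
\end{pro}

\begin{proof}
Pull the section back to $\C^{N+1}\setminus\{0\}$. We get a logarithmic jet differential $\omega$, homogeneous of degree $-cm$. Near a point of $\{Q=0\}$, take $u=Q$ as one of the coordinates. Then $\omega$ is a polynomial of degree at most $m$ in the $u_j/u_0$, with coefficients holomorphic on $J$. Thus $P=u_0^m\omega$ is holomorphic and lies locally in $(u_0,\dots,u_k)^m$. Where $Q\ne0$ this ideal is the unit ideal. By Hartogs' theorem and homogeneity, $P$ is a polynomial of degree $(d-c)m$.
\end{proof}

\subsection{Two curves}

Here we need jet differentials on a variety that changes with $d$, so the constants must be uniform. Let $Y$ be a projective manifold of dimension $q$, with a hermitian metric on $T_Y$. For a unit vector $e\in T_{Y,z}$, consider the real $(1,1)$-form at $z$
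\[
\chi(e):=-\tfrac{i}{2\pi}\langle\Theta_{T_Y}e,e\rangle .
\]
Let $e_1,\dots,e_k$ be uniformly distributed unit vectors of $T_{Y,z}$. Let $(x_1,\dots,x_k)$ be a random point of the simplex $\{x_j\ge0,\ \sum x_j=1\}$ with density proportional to $(x_1\cdots x_k)^{q-1}$. The vectors and the point are chosen independently. The holomorphic Morse inequalities on the Green--Griffiths jet space, with the Morse integral computed in \cite[\S2]{Dem}, give the following.

\begin{dem}
Let $\mathcal L$ be a $\mathbb Q$-line bundle on $Y$ with smooth curvature form $\theta$, and put $\eta=\theta+\sum_{j=1}^k\frac{x_j}{j}\chi(e_j)$. If
\[
\int_Y\EE\big[\mathbf 1_{\{\eta\text{ has at most one negative eigenvalue}\}}\;\eta^q\big]>0,
\]
then $E^{GG}_{k,m}T_Y^*\otimes\mathcal L^{m}$ has a nonzero global section for all sufficiently large and divisible $m$.
\end{dem}

\begin{lem}\label{unif}
There is an integer $B>0$, depending only on $q$, such that for every $Y$, every very ample $A$ on $Y$ and every $k\geq1$, the conclusion of the criterion holds for
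\[
\mathcal L=\frac1{kq}\Big(B\big(K_Y+(2q+2)A\big)-h_kK_Y\Big).
\]
\end{lem}

\begin{proof}
Give $Y$ the Fubini--Study metric $\omega\in c_1(A)$. Curvature decreases in subbundles, so $\chi(e)+2\omega\ge0$. The sum of $\chi$ over an orthonormal basis is a form $\rho\in c_1(K_Y)$, and $\EE\,\chi(e_j)=\rho/q$. Hence $\sigma:=\rho+(2q+2)\omega$ satisfies
\[
\sigma\ge2\omega,\qquad-\sigma\le\chi(e)\le\sigma .
\]
Take $\theta=(B\sigma-h_k\rho)/(kq)$. Then $kq\,\eta=B\sigma+kq\,\xi$, where
\[
\xi=\sum_jx_j\Big(\frac{\chi(e_j)}{j}-\frac{h_k\rho}{kq}\Big).
\]
Fix $z\in Y$, and let $Z=kq\,|\xi|$, where $|\cdot|$ is the operator norm relative to $\sigma$. We claim that $\EE Z^{2q}\le M$ for a constant $M$ depending only on $q$.

Realize $x_j=y_j/y$, where the $y_j$ are independent Gamma variables of parameter $q$ and $y=\sum y_j$. Then $y$ is independent of $\xi$, and $\EE y^{2q}\ge(kq)^{2q}$. The form $y\xi$ has mean zero. It is a sum of $k$ independent terms, the $j$-th of norm at most $y_j(1/j+h_k/k)$, and
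\[
\sum_j(1/j+h_k/k)^2\le4\sum_j j^{-2}<7.
\]
Centre these terms and apply the Marcinkiewicz--Zygmund inequality to each matrix entry. This gives $\EE|y\xi|^{2q}\le M$, which proves the claim.

If $Z\le B/2$, then $kq\,\eta\ge(B/2)\sigma$. Otherwise $|(kq\,\eta)^q|\le(3Z)^q\sigma^q$. So $(kq)^q$ times the integrand of the criterion is at least
\[
\Big((B/2)^q\big(1-M(2/B)^{2q}\big)-3^qM(2/B)^q\Big)\sigma^q .
\]
This is positive once $B$ is large in terms of $q$.
\end{proof}

\begin{pro}\label{two}
There is a constant $B_N$ with the following property. Let $s=2$ and $k\le d$, and let $D=\{Q=0\}\subset\PP^N$ be smooth of degree $d$. For some $m\ge1$ such that $a=mh_k/(2Nk)$ is an integer, there is a nonzero polynomial of type $(B_Nmd/k,\,m)$ which is $Q$-admissible for $\fb_a$.
\end{pro}

\begin{proof}
Let $Y$ be the blow-up of $\PP^N\times\PP^N$ along $D\times D$, with exceptional divisor $E$, and let $H$ be the pullback of $\mathcal O(1,1)$. Then $q=2N$ and $K_Y=E-(N+1)H$. The ideal of $D\times D$ twisted by $\mathcal O(d,d)$ is globally generated, so $A=(d+1)H-E$ is very ample. In Lemma~\ref{unif} we have
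\[
kq\,\mathcal L=\Big(B\big((2q+2)(d+1)-N-1\big)+(N+1)h_k\Big)H-\big(h_k+(2q+1)B\big)E .
\]
Since $h_k\le d$, we obtain a nonzero section of $E^{GG}_{k,m}T_Y^*\otimes\mathcal O(\beta H-aE)$ with $2\beta\le B_Nmd/k$. Restrict it to $Y\setminus E$ and pull it back to the product of the two affine cones. By Hartogs' theorem, it becomes a polynomial $P$ of bidegree $(\beta,\beta)$ and weight $m$.

As $(u_0,v_0)^a\subset\fb_a$, admissibility needs to be checked only over points of $(\C^{N+1}\setminus\{0\})^2$ where $u=Q(F)$ and $v=Q(G)$ both vanish. Complete $u,v$ to local coordinates $(u,v,\zeta)$. Modulo $(u_0,v_0)^a$, write $P$ as a finite sum $\sum c_l\,p_l$. Here the $p_l$ are polynomials in the $u_j,v_j$, and the $c_l$ are linearly independent holomorphic functions of the jet of $\zeta$. In the chart $v=u\tau$ of the blow-up, $P$ is divisible by $u_0^a$. Hence so is each $p_l(u,u\tau)$. The other chart is symmetric, so $p_l\in\fb_a$.
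\end{proof}

\begin{lem}\label{univ}
In Propositions~\ref{one} and~\ref{two}, for some $m$ there is a nonzero universally admissible polynomial $P\in\C[S\times J]$ of the stated type.
\end{lem}

\begin{proof}
For each $Q$ defining a smooth hypersurface, record $m$, the degrees of $P$, the exponent $\nu$, and a bound for the degrees of the multipliers expressing $\fm^\nu P\subset\fc_Q$. There are countably many such data, so one of them occurs for a Zariski dense set of $Q$. For these data, the inclusion is a finite homogeneous linear system in the coefficients of $P$ and of the multipliers, depending polynomially on $Q$. Having a solution with $P\ne0$ is a constructible condition. Thus there is such a solution over the field $\C(S)$, and we clear denominators.
\end{proof}

\section{Removing the base locus}

\subsection{Slanted vector fields at two points}

The next construction adapts those of \cite{Siu,Mer,Dar2}. Its essential feature is that the cost of a derivation does not depend on $d$. Put $\kappa:=2k+2$.

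\begin{pro}\label{slant}
Assume $d>(N+1)\kappa$. Let $P$ be universally admissible for $\fc$, of type $(b,w)$. Let $(Q,\gamma)\in S\times J$, with $\gamma=(F,G)$ regular and $Q(F(0))\,Q(G(0))\ne0$. If $P$ has multiplicity $\mu$ at $(Q,\gamma)$, then there is a $Q$-admissible polynomial of type $(b+\mu\kappa^2,\,w+\mu\kappa^2)$ that does not vanish at $\gamma$.
\end{pro}

\begin{proof}
The jet $\gamma$ defines a closed subscheme $\Gamma\subset\PP^N$ of length $s(k+1)\le\kappa$, whose ideal sheaf is therefore $\kappa$-regular. So the map
\[
\ev\colon S_\kappa\to R^s,\qquad A\mapsto(A(F),A(G)),
\]
is onto at $\gamma$, and its kernel $I_\Gamma(\kappa)$ satisfies $S_{d-\kappa}\cdot I_\Gamma(\kappa)=I_\Gamma(d)$.

Now let the jet vary. Choose a maximal minor $\Delta\in\C[J]$ of $\ev$ with $\Delta(\gamma)\ne0$. It is homogeneous of degree $\kappa(k+1)$ in each of $F$ and $G$, and of weight $sk(k+1)/2$. Its total degree and its weight are thus at most $\kappa^2$. The adjugate matrix defines a linear map $\Xi\colon R^s\to S_\kappa$, with entries in $\C[J]$, such that $\ev\circ\,\Xi=\Delta\cdot\mathrm{id}$.

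Every monomial of degree $d-1$ is divisible by some $X_l^{\kappa-1}$. So there are linear maps $L_{i,l}\colon S\to S_{d-\kappa}$ with $\partial_iQ=\sum_lX_l^{\kappa-1}L_{i,l}(Q)$ for all $Q$. Let $\mathbf e_0,\dots,\mathbf e_N$ be the standard basis. Consider the following polynomial vector fields $\delta$ on $S\times J$, together with those obtained by exchanging the roles of $F$ and $G$:
\begin{align*}
\text{(a)}\quad&\delta F=t^jF,&&\delta G=0,&&\delta Q=0;\\
\text{(b)}\quad&\delta F=\Delta\,t^j\mathbf e_i,&&\delta G=0,&&\delta Q=-\textstyle\sum_lL_{i,l}(Q)\;\Xi(t^jF_l^{\kappa-1},0);\\
\text{(c)}\quad&\delta F=0,&&\delta G=0,&&\delta Q=A'\cdot\big(\Delta A-\Xi(\ev A)\big).
\end{align*}
Here $0\le j\le k$, $0\le i\le N$, $A\in S_\kappa$ and $A'\in S_{d-\kappa}$.

Put $u=Q(F)$ and $v=Q(G)$. The identity $\ev\circ\,\Xi=\Delta\cdot\mathrm{id}$ shows that the fields (b) and (c) annihilate $u$ and $v$. The field (a) gives $\delta u=d\,t^ju$ and $\delta v=0$, an infinitesimal multiplication by a unit. Hence all these fields preserve $\fc_S$. They also preserve universal admissibility, because $\fm^\nu P\subset\fc_S$ implies $\fm^{\nu+1}\delta P\subset\fc_S$.

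Each field is homogeneous for the two degrees and for the weight. The field (a) preserves the degrees and lowers the weight by $j$. The field (c) shifts all three as multiplication by $\Delta$ does, and (b) shifts them as $\Delta\,\partial/\partial F_{i,j}$ does. So each field takes type $(b,w)$ to type $(b+\kappa^2,w+\kappa^2)$.

At the given point, the fields (c) span $I_\Gamma(d)\subset S$, and the fields (b) project onto a spanning set of the tangent space of $J$. Together they span the kernel of the differential of $(u,v)\colon S\times J\to R^s$. Since $u$ and $v$ are units there, the images of the fields (a) span $R^s$. Thus our fields span the whole tangent space. Some derivative $\delta_1\cdots\delta_\mu P$ is therefore nonzero at $(Q,\gamma)$, and we specialize it at $Q$.
\end{proof}

\subsection{A multiplicity estimate}

It remains to bound $\mu$ at {\em every} regular jet. We do so by realizing the hypersurface as a linear section in a way that depends on the jet.

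\begin{thm}\label{mult}
Let $M=2n+3$ and $N+1=M(n+1)$. Let $P$ be a nonzero polynomial of type $(b,w)$ on $S^{(N)}\times J^{(N)}$. Then a generic $Q\in S^{(n)}$ has the following property. For every regular $\gamma\in J^{(n)}$, there are $\widetilde Q\in S^{(N)}$ and an injective linear map $L\colon\C^{n+1}\to\C^{N+1}$ such that
\[
\widetilde Q\circ L=Q\qquad\text{and}\qquad\mult_{(\widetilde Q,L\gamma)}P\le w+b/d .
\]
\end{thm}

We use a standard form of the Schwartz--Zippel lemma with multiplicities. Let $\boldsymbol\mu_d$ be the group of $d$-th roots of unity.

\begin{lem}\label{grid}
A polynomial $\varphi$ on $\C^M$ of degree less than $\sigma d$ which vanishes to order at least $\sigma$ at every point of $\boldsymbol\mu_d^M$ is zero. For fixed $\sigma,d,M$, this remains true after any sufficiently small displacement of these points.
\end{lem}

\begin{proof}
Write $\varphi(\lambda)=\sum_\beta\varphi_\beta(\lambda)\prod_i(\lambda_i^d-1)^{\beta_i}$, where each $\varphi_\beta$ has degree less than $d$ in each variable. Only indices with $|\beta|<\sigma$ occur. If $\varphi\neq0$, take $|\beta|$ minimal with $\varphi_\beta\ne0$, and a point of $\boldsymbol\mu_d^M$ where $\varphi_\beta\ne0$. The $\lambda_i^d-1$ are local coordinates there, so $\varphi$ has order $|\beta|<\sigma$ at that point. The second assertion holds because injectivity of a linear map is an open condition.
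\end{proof}

\begin{proof}[Proof of Theorem~\ref{mult}]
Call a pair $(Q,\gamma)$, with $\gamma$ regular, \textsl{exceptional} if no such $(\widetilde Q,L)$ exists. This condition is constructible and invariant under $\GL_{n+1}$. Let $\Sigma\subset S^{(n)}$ be the set of $Q$ that have an exceptional jet with $F(0)=\mathbf e_0$ and $G(0)=\mathbf e_1$. The forms that have some exceptional jet make up $\GL_{n+1}\cdot\Sigma$. The set $\Sigma$ is stable under the subgroup fixing $\mathbf e_0$ and $\mathbf e_1$, which has codimension $2n+2$. So it is enough to show that $\Sigma$ has codimension at least $M$.

Suppose instead that $\Sigma$ contains a smooth locally closed subvariety $\Sigma_0$ of codimension at most $M-1$, and pick $Q_0\in\Sigma_0$. Choose $Q_1,\dots,Q_{M-1}$ spanning $S^{(n)}$ modulo $T_{Q_0}\Sigma_0$, and define $Q_M$ by $Q_1+\dots+Q_M=Q_0$. On $\C^{N+1}=(\C^{n+1})^M$ consider the form
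\[
\widetilde Q_0\big(X^{(1)},\dots,X^{(M)}\big)=Q_1\big(X^{(1)}\big)+\dots+Q_M\big(X^{(M)}\big).
\]
For $\lambda\in\C^M$ and $\phi\in\GL_{n+1}^M$, put
\[
L_{\lambda,\phi}X=(\lambda_1\phi_1X,\dots,\lambda_M\phi_MX).
\]
When $(\widetilde Q,\phi)=(\widetilde Q_0,\mathrm{id})$, the map $\lambda\mapsto\widetilde Q\circ L_{\lambda,\phi}$ is $\lambda\mapsto\sum\lambda_i^dQ_i$. It sends each $\zeta\in\boldsymbol\mu_d^M$ to $Q_0$ and is transverse to $\Sigma_0$ there. Hence, for every $(\widetilde Q,\phi)$ close enough to $(\widetilde Q_0,\mathrm{id})$, there are points $\lambda_\zeta$, as close as we wish to the points $\zeta$, with
\[
\widetilde Q\circ L_{\lambda_\zeta,\phi}\in\Sigma_0 .
\]
The maps $L_{\lambda_\zeta,\phi}$ are injective. Let $\sigma=\lfloor b/d\rfloor+1$. By the definition of $\Sigma$, there are jets $\gamma_\zeta$ based at $(\mathbf e_0,\mathbf e_1)$ such that $P$ has multiplicity at least $w+\sigma$ at $(\widetilde Q,L_{\lambda_\zeta,\phi}\gamma_\zeta)$.

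View $P$ as a polynomial in the coordinates of positive weight. Its degree in them is at most $w$. Fix a monomial of maximal degree, with coefficient $c(\widetilde Q,F(0),G(0))\not\equiv0$. Up to a constant factor, $c$ is a partial derivative of $P$ of order at most $w$. Therefore
\[
\varphi(\lambda)=c\big(\widetilde Q,\,L_{\lambda,\phi}\mathbf e_0,\,L_{\lambda,\phi}\mathbf e_1\big)
\]
vanishes to order at least $\sigma$ at every $\lambda_\zeta$. Its degree is at most $b<\sigma d$, so $\varphi=0$ by Lemma~\ref{grid}. Taking $\lambda=(1,\dots,1)$, we get
\[
c\big(\widetilde Q,(\phi_i\mathbf e_0)_i,(\phi_i\mathbf e_1)_i\big)=0
\]
for all $(\widetilde Q,\phi)$ near $(\widetilde Q_0,\mathrm{id})$. These arguments fill an open set, so $c\equiv0$. This is a contradiction.
\end{proof}

\section{Proof of the Main Theorem}

We bound the preimages of one curve from below and the common preimages of two curves from above. For algebraically nondegenerate curves, part (i) of the next theorem is due to Huynh, Vu and Xie \cite{HVX}. See Brotbek and Deng \cite{BD} for a level-one estimate without nondegeneracy.

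\begin{thm}\label{both}
There is a constant $C$, depending only on $n$, such that a generic hypersurface $D\subset\PP^n$ of degree $d\ge C$ has the following properties.
\begin{itemize}
\item[\rm(i)] Every nonconstant entire curve $f$ satisfies $d\,T_f(r)\le C\,N_f^{[1]}(r,D)\ \|$.
\item[\rm(ii)] Any two distinct nonconstant entire curves $f,g$ satisfy
\[
N_{f,g}^{[1]}(r,D)\le\frac{C\,d}{\log d}\,\big(T_f(r)+T_g(r)\big)\quad\|.
\]
\end{itemize}
\end{thm}

\begin{proof}
Let $N=(2n+3)(n+1)-1$, and let $d$ be large in terms of $n$. By Brotbek's theorem \cite{Bro}, a generic $D$ contains no nonconstant entire curve. Lemma~\ref{univ} provides a nonzero universally admissible polynomial $P$ on $S^{(N)}\times J^{(N)}$, of type $(b,m)$, in each of two settings:
\begin{align*}
\text{(i)}\quad&s=1,\quad k=N,&&\fc=\fa_m,&&b=(d-c)m,\quad c=\lfloor d/(15N^N)\rfloor-2;\\
\text{(ii)}\quad&s=2,\quad k=\lfloor d^{1/4}\rfloor,&&\fc=\fb_a,&&b=B_Nmd/k,\quad a=mh_k/(2Nk).
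\end{align*}
In both, $b\le md$ and $d>(N+1)\kappa$, where $\kappa=2k+2$. Let $D=\{Q=0\}$, with $Q$ generic in the sense of Theorem~\ref{mult} for both polynomials. This condition does not depend on the curves.

Given the curves, choose $\ell$, $x$, $y$ as in Theorem~\ref{nev}. For $z_0$ outside a discrete set, $x$ and $y$ are holomorphic at $z_0$, the curves are immersive at $z_0$, and $f(z_0)$, $g(z_0)$ are distinct points outside $D$. Then $\gamma=(j_kx(z_0),j_ky(z_0))$ is regular. Theorem~\ref{mult} gives $(\widetilde Q,L)$ such that $P$ has multiplicity at most $2m$ at $(\widetilde Q,L\gamma)$.

Apply Proposition~\ref{slant} at that point, and pull the resulting polynomial back by $L$. Since $L$ is injective and $\widetilde Q\circ L=Q$, the ideals $\fm$ and $\fc_{\widetilde Q}$ pull back to $\fm$ and $\fc_Q$. We obtain a $Q$-admissible polynomial $P'$ on $J^{(n)}$ with $P'(\gamma)\ne0$, of type
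\[
\big(b+2\kappa^2m,\ m+2\kappa^2m\big).
\]
So Theorem~\ref{nev} applies in $\PP^n$.

In setting (i) it gives
\[
(c-1-4\kappa^2)\,T_f(r)\le(1+2\kappa^2)\,N_f^{[1]}(r,D)+o(T_f(r))\quad\|.
\]
Here $\kappa$ depends only on $n$ and $c$ grows linearly with $d$, which proves (i).

In setting (ii), since $a\le m$, it gives
\[
N_{f,g}^{[1]}(r,D)\le\Big(\frac{2N}{h_k}\big(B_Nd+k(2+4\kappa^2)\big)+o(1)\Big)\big(T_f(r)+T_g(r)\big)\quad\|.
\]
Here $k\kappa^2=O(d^{3/4})$ and $h_k\ge\log(k+1)\ge\frac14\log d$, which proves (ii).
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Insert Theorem~\ref{both}(i), for $f$ and for $g$, into (ii). This gives the inequality with $C_n=C^2$, where we take $C>1$. If $f\neq g$ and $f^{-1}(D)=g^{-1}(D)$, the three counting functions coincide, and they are unbounded by (i). Hence $\log d\le2C_n$.
\end{proof}

\begin{proof}[Proof of the Corollary]
Embed $X$ in $\PP^n$ by $A$. For large $d$, the restriction $H^0(\PP^n,\mathcal O(d))\to H^0(X,dA)$ is onto. So a generic $D\in|dA|$ is cut out by a hypersurface to which the Main Theorem applies. If $f\ne g$, there is an affine line in $\C^p$ on which $f$ and $g$ are nonconstant and distinct. Their restrictions to it have the same preimage of $D$, a contradiction.
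\end{proof}

\end{document}
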